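# The approximability of hitting and covering with rectangles in the plane

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the approximability of Hitting Set for points and axis-parallel rectangles in the plane. Every constant factor is NP-hard. The $O(\log\log n)$ ratio of Aronov, Ezra and Sharir is optimal unless NP has randomized quasi-polynomial algorithms. For covering points by rectangles, we prove NP-hardness within $(\log n)^{1-\eta}$ for every $\eta>0$, so the greedy algorithm is nearly optimal. The covering bound extends to balls in $\mathbb R^3$ and halfspaces in $\mathbb R^4$. We also answer a question of Chan, van Dijk, Fleszar, Spoerhase and Wolff: the approximation threshold of Constrained Stabbing and of Cardinality Stabbing is $\Theta(\log\log n)$.

## 1. Introduction

Let $P$ be a finite set of points and $\mathcal R$ a finite set of axis-parallel rectangles in the plane. Put $n=|P|+|\mathcal R|$.

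- **Rectangle Hitting** asks for a smallest subset of $P$ that meets every rectangle.
- **Rectangle Cover** asks for a smallest subfamily of $\mathcal R$ that covers $P$.

A central question in geometric approximation is how far geometry allows one to improve on the $O(\log n)$ ratio for general Set Cover.

### Previous results

Small $\varepsilon$-nets give good approximations [BG]. In this way Aronov, Ezra and Sharir [AES] obtained ratio $O(\log\log\mathrm{OPT})$ for Rectangle Hitting and for unweighted hitting of boxes in $\mathbb R^3$. For Rectangle Cover the best known ratio is logarithmic. Pach and Tardos [PT] showed that the underlying $\varepsilon$-net bounds are tight. Their result limits rounding of the standard linear program, but does not limit other algorithms.

Both problems are APX-hard (see Chan and Grant [CG]). To our knowledge, a constant-factor approximation had not been excluded for either. Recently Elbassioni, Gajjala and Ray [EGR] used the Unique Games theorem to exclude every constant factor in higher dimensions, namely for hitting boxes in $\mathbb R^3$ and halfspaces in $\mathbb R^6$.

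Chan, van Dijk, Fleszar, Spoerhase and Wolff [CDFSW] studied stabbing rectangles by horizontal segments. A segment *stabs* a rectangle if it meets both its left and right edges. When the segments are unrestricted, minimizing their total length now has a PTAS [KSW]. When they must come from a given set, the problem is called **Constrained Stabbing** (minimize the length) or **Cardinality Stabbing** (minimize the number). The authors of [CDFSW] proved both APX-hard and observed that [AES] applies to the second. They asked whether the two problems have constant-factor approximations.

### New results

**Theorem 1 (hitting).**

(a) Rectangle Hitting is NP-hard to approximate within any constant factor.

(b) There is $\gamma>0$ such that Rectangle Hitting has no randomized quasi-polynomial-time $\gamma\log\log n$-approximation, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\,n})$.

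**Theorem 2 (covering).**

(a) For every fixed $\eta\in(0,1)$, Rectangle Cover is NP-hard to approximate within $(\log n)^{1-\eta}$.

(b) There is $\gamma>0$ such that Rectangle Cover has no polynomial-time $\gamma\log n/\log\log n$-approximation, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$.

**Theorem 3 (algorithms).**

(a) Minimum-*weight* hitting set for axis-parallel boxes in $\mathbb R^3$ has a randomized polynomial-time $O(\log\log n)$-approximation.

(b) For every integer $1\le d\le\log n$, Rectangle Hitting has a randomized $O(d)$-approximation running in time $2^{O(n^{2/d}\log^2n)}$.

Theorem 3(b) explains why Theorem 1(b) needs a superpolynomial reduction. No factor tending to infinity can be NP-hard for Rectangle Hitting unless NP has randomized subexponential algorithms.

**Corollary 4.**

(a) Constrained Stabbing and Cardinality Stabbing have randomized $O(\log\log n)$-approximations. Both lower bounds of Theorem 1 hold for them, even when all segments have the same length.

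(b) Theorem 2 also holds for covering by balls in $\mathbb R^3$, for hitting boxes in $\mathbb R^4$, and for hitting and covering with halfspaces in $\mathbb R^4$. Theorem 1 also holds for hitting balls in $\mathbb R^3$.

Thus, under the stated assumptions, the threshold for hitting boxes is $\Theta(\log\log n)$ in dimensions 2 and 3, and $(\log n)^{1-o(1)}$ in every fixed higher dimension. For halfspaces, dimension 4 is the smallest possible, since hitting halfspaces in $\mathbb R^3$ has a PTAS [MuR].

A factor $\log\log n$ remains between the bounds for Rectangle Cover. All our hitting results concern a given set of candidate points, not piercing by arbitrary points.

### Method and credit

We prove two general transfer theorems. Theorem 6 lifts an arbitrary hypergraph to points and rectangles, and almost preserves its normalized hitting number. Theorem 7 converts an arbitrary system of monotone two-variable constraints on a bipartite graph into Rectangle Cover, losing only a factor 2. We apply them to standard Label Cover instances. Unique Games are not used.

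Two ideas come from $\varepsilon$-net lower bounds. Revealing one coordinate digit by digit, with a union bound over all subsets, is due to Chen, Pach, Szegedy and Tardos [CPST] and to [PT]. The digit-by-digit construction of an uncovered point in Section 5 adapts the dual construction of [PT]. What is new is that these constructions can carry an arbitrary instance while preserving its *integral* optimum.

Theorem 3(a) is a short combination of the anchored boxes of [AES] with quasi-uniform sampling [V, CGKS].

## 2. Preliminaries

Logarithms are binary, and $[m]=\{1,\dots,m\}$.

### Prefix instances

In a *prefix instance*, each point is a pair of words over $\{0,\dots,D-1\}$. All first words have the same length, and so do all second words. A range is specified by two prefixes. It contains the points whose first and second words begin with those prefixes.

If we read words as integers in base $D$, each range becomes an axis-parallel rectangle. All our hard instances are prefix instances. We identify other finite sets with sets of digits as needed.

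### Label Cover

A *projection game* consists of a bipartite multigraph, an alphabet $\Sigma$, and a possibly partial map $\pi:\Sigma\to\Sigma$ for each edge $uv$. Labels $a$ for $u$ and $b$ for $v$ *satisfy* the edge if $\pi(a)=b$. The *value* of the game is the largest fraction of edges satisfied by a labeling.

We use three published results. In the two reductions, $s$ is the size of a 3SAT formula, and satisfiable formulas give games of value 1.

1. For every $r$, 3SAT reduces in time $s^{O(r)}$ to games with total maps, alphabet size at most $7^r$ and degree at most $5^r$. Unsatisfiable formulas give value $2^{-\Omega(r)}$. This is the 3SAT-5 game [F] with parallel repetition [R].
2. There is a constant $A$ with the following property. For every $\rho=\rho(s)\le1/4$, 3SAT reduces to games with $\mathrm{poly}(s/\rho)$ edges and $\log|\Sigma|\le\rho^{-A}$, in time $\mathrm{poly}(s,1/\rho,|\Sigma|)$. Unsatisfiable formulas give value at most $\rho$ [MoR].
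3. If a projection game has value at most $\rho$, its $r$-fold parallel repetition has value at most $(4\rho)^{r/4}$ [DS].

**Lemma 5.** Given $\ell\ge2$, a formula of size $s$ can be transformed into a projection game on $N$ vertices with the following properties.

- **Yes.** If the formula is satisfiable, some labeling satisfies every edge.
- **No.** If it is unsatisfiable, and at least $3N/4$ vertices receive lists of at most $\ell$ labels, then some edge between two of these vertices is satisfied by no pair from their lists.

Either of the following sets of parameters can be achieved.

(i) The time is $s^{O(\log\ell)}$, the alphabet size and degree are $\ell^{O(1)}$, and the maps are total.

(ii) For fixed $\eta\in(0,1)$ and $\ell=O(\log s)$, the time is polynomial and $\log|\Sigma|=O(\ell^\eta)$.

*Proof.* First obtain a game whose value in the unsatisfiable case is less than $1/(2\ell^2)$. For (i), use result 1 with $r=O(\log\ell)$. For (ii), use result 2 with $\rho=\ell^{-\eta/A}/4$, and then result 3 with $r=\lceil16A/\eta\rceil$.

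Let $F$ be the edge multiset. For each edge $f=uv$, create clones $u_f$ and $v_f$, so that $N=2|F|$. For each edge $uv$, impose its constraint between every clone of $u$ and every clone of $v$. This at most squares the maximum degree, and the Yes property holds.

Suppose some lists violate the No property. At most $|F|/2$ clones have no list. Hence, for at least half the original edges, both ends have a clone with a list. For each original vertex that has such a clone, fix one and draw a uniform label from its list, if the list is nonempty. Each of those edges is satisfied with probability at least $\ell^{-2}$. The original value is therefore at least $1/(2\ell^2)$, a contradiction. ∎

## 3. Lifting a hypergraph to the plane

A *matching* in a hypergraph is a family of pairwise disjoint edges.

**Theorem 6.** Let $H=(V,E)$ be a hypergraph with $h$ vertices, nonempty edges and minimum hitting set size $\tau$. Suppose $E$ is given as a disjoint union of $c$ matchings, possibly empty, where $c$ is a power of two. Let $0<\varepsilon\le1$ and $L=\lceil c^2/\varepsilon\rceil$.

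(a) In time $(2hc)^{O(L)}$ one can compute an integer $K\le(2hc)^L$ and sample a prefix instance of Rectangle Hitting such that
$$\mathrm{OPT}\le K\tau\ \text{ always},\qquad \mathbb E\,\mathrm{OPT}\ge K(\tau-\varepsilon h).$$

(b) Suppose $c$, $\varepsilon$ and the maximum edge size are constants. Then one can compute, in deterministic polynomial time, an integer $K'$ and a prefix instance with
$$K'(\tau-\varepsilon h)\le\mathrm{OPT}\le K'\tau.$$

### Construction

Index the matchings as $M_j$, $j\in\mathbb Z_c$. Let $G$ be a vector space over $\mathbb F_2$ with $h\le|G|<2h$.

For each $j$, the edges of $M_j$, together with the remaining singletons, partition $V$ into at most $h$ parts. Choose $g_j:V\to G$ whose nonempty fibers are these parts. For $e\in M_j$, write $g_j(e)$ for the common value on $e$.

Put $\Gamma=G\times\mathbb Z_c$ and $K=|\Gamma|^L$. The point set is $V\times\Gamma^L$. We call $(a,y)$ a *copy* of $a$, and write $y_t=(u_t,w_t)$ for $t\in[L]$. Its second word is
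$$u_Lw_L\,u_{L-1}w_{L-1}\cdots u_1w_1\,a.$$
Its first word is $x_1\cdots x_L$, where each $x_t\in\Gamma$ is written as two digits. We define $x_t$ in round $t$, maintaining the following invariant.

> $(I_t)$ For each $a\in V$, the map $y\mapsto(x_1,\dots,x_t,y_{t+1},\dots,y_L)$ is a bijection of $\Gamma^L$.

The invariant $(I_0)$ is trivial.

A *cell of round $t$* is named by a tuple
$$(x_1,\dots,x_{t-1};\ u_t;\ y_{t+1},\dots,y_L).$$
It consists of the points having these values. There are $K/c$ cells in each round, and they partition the points. By $(I_{t-1})$, each cell contains exactly $c$ copies of each vertex, one for each value of $w_t$.

For every cell name $C$ and every vertex $a$, draw an independent uniform shift $\sigma_{C,a}\in\mathbb Z_c$. A copy of $a$ in $C$ receives the *slot* $j=w_t+\sigma_{C,a}$, and we set
$$x_t=\bigl(u_t+g_j(a),\ j\bigr).$$
Given $a$ and $(x_1,\dots,x_t,y_{t+1},\dots,y_L)$, we recover in turn $j$, $u_t$, the cell name and $w_t$. Thus $(I_t)$ holds.

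For each cell $C$ of round $t$ and each edge $e\in M_j$, create the rectangle $R(C,e)$ with prefixes
$$x_1\cdots x_{t-1}\,\bigl(u_t+g_j(e),\,j\bigr)\qquad\text{and}\qquad u_Lw_L\cdots u_{t+1}w_{t+1}\,u_t.$$
A copy of $a$ lies in it exactly when that copy lies in $C$, has slot $j$, and satisfies $g_j(a)=g_j(e)$. Hence:

> $(*)$ The points of $R(C,e)$ are exactly the copies of the vertices of $e$ that lie in $C$ and have slot $j$. There is one for each vertex of $e$.

### Proof of Theorem 6(a)

By $(*)$, all copies of a hitting set of $H$ together hit every rectangle. So $\mathrm{OPT}\le K\tau$.

**Step 1: an inequality in each cell.** Let $S$ be any set of points. Let $p_S(C,a)$ be the fraction of the $c$ copies of $a$ in $C$ that belong to $S$, and put
$$q_S(C,e)=\prod_{a\in e}\bigl(1-p_S(C,a)\bigr).$$
Select each vertex $a$ independently with probability $p_S(C,a)$, and then add a vertex from each missed edge. The result hits $H$, so
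$$\tau\le\frac{|S\cap C|}{c}+\sum_{e\in E}q_S(C,e).$$
Summing over the $LK/c$ cells of all rounds gives
$$K\tau-|S|\le\frac cL\sum_{e\in E}\sum_Cq_S(C,e).\tag{1}$$

**Step 2: splitting the sum into pieces.** Fix an edge $e$. Let $G_e$ be the span of $\{g_j(a):a\in e,\ j\in\mathbb Z_c\}$. Partition the copies of the vertices of $e$ into *$e$-pieces*, according to the coset of $(u_1,\dots,u_L)$ modulo $G_e^L$. This partition does not depend on the shifts.

For these copies, the $G$-component of $x_i$ is congruent to $u_i$ modulo $G_e$. The name of a cell $C$ therefore determines one $e$-piece $\Pi$ that contains all copies in $C$ of vertices of $e$. We write $C\sim\Pi$.

Call $S\subseteq\Pi$ *feasible* if it hits $R(C,e)$ for every $C\sim\Pi$. The set $\Pi$ itself is feasible. Define
$$Z_{e,\Pi}=\max_{S\subseteq\Pi\text{ feasible}}\ \sum_{C\sim\Pi}q_S(C,e).$$
A hitting set of the whole instance meets each piece in a feasible set. By (1),
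$$K\tau-\mathrm{OPT}\le\frac cL\sum_{e,\Pi}Z_{e,\Pi}.\tag{2}$$

**Step 3: bounding one piece.** Fix $S\subseteq\Pi$ before drawing the shifts. Reveal the shifts cell by cell, in order of rounds.

When we reach a cell $C\sim\Pi$, its points are already determined, and so is $q=q_S(C,e)$. The copy of $a$ that receives a specified slot is uniform among its $c$ copies, independently for different $a$. By $(*)$, the conditional probability that $S$ hits $R(C,e)$ is $1-q$.

Since $(1-q)\exp(q)\le1$, successive conditioning gives
$$\mathbb E\Bigl[\mathbf 1[S\text{ is feasible}]\,\exp\Bigl(\sum_{C\sim\Pi}q_S(C,e)\Bigr)\Bigr]\le1.$$
Summing over all $S\subseteq\Pi$ yields $\mathbb E\exp(Z_{e,\Pi})\le2^{|\Pi|}$. By Jensen's inequality,
$$\mathbb E\,Z_{e,\Pi}\le|\Pi|.\tag{3}$$

Finally, $\sum_{e,\Pi}|\Pi|=K\sum_e|e|\le Kch$. By (2) and (3),
$$\mathbb E[K\tau-\mathrm{OPT}]\le c^2hK/L\le\varepsilon hK.$$
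The instance has $hK$ points and at most $LhK$ rectangles, which gives the time bound. ∎

### Proof of Theorem 6(b)

Let $k$ be the maximum edge size, so $|G_e|\le2^{kc}$. The points of an $e$-piece $\Pi$ only ever lie in cells $C\sim\Pi$. Hence $Z_{e,\Pi}$ is a function of the shifts $\sigma_{C,a}$ with $C\sim\Pi$ and $a\in e$. This is a fixed set of at most
$$\Lambda=Lk\,(2^{kc}c)^L$$
variables, and $\Lambda$ is a constant.

Inequality (2) holds for every choice of shifts. Inequality (3) remains true when the shifts are only $\Lambda$-wise independent and uniform. Such shifts have a uniform sample space $\Omega$ of polynomial size: evaluate a random polynomial of degree less than $\Lambda$ over a sufficiently large binary field, and keep $\log c$ bits of each value.

Take the disjoint union of the instances for all $\omega\in\Omega$, by prepending $\omega$ to every word and prefix. Optima add, so $K'=|\Omega|K$ works. ∎

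## 4. Proof of Theorem 1

We apply the reduction of Lund and Yannakakis [LY], keeping track of degrees, and then Theorem 6.

Take the game of Lemma 5(i). We need a family $\mathcal Z$ of subsets of $\Sigma$ with the following property. For all disjoint $A,B\subseteq\Sigma$ of size at most $\ell$, some $Z\in\mathcal Z$ avoids $A$ and contains $B$.

A random set works for a given pair with probability at least $4^{-\ell}$, and there are at most $(|\Sigma|+1)^{2\ell}$ pairs. Greedy selection therefore finds such a family of size $2^{O(\ell)}$, in time $2^{\mathrm{poly}(\ell)}$.

The hypergraph $H$ has a vertex $(w,a)$ for each game vertex $w$ and label $a$. Thus $h=N|\Sigma|$. For each game edge $uv$ with map $\pi$, and each $Z\in\mathcal Z$, it has the edge
$$\{(u,a):\pi(a)\in Z\}\ \cup\ \{(v,b):b\notin Z\}.$$
This edge is nonempty because $\pi$ is total.

In the Yes case, a satisfying labeling hits all edges, so $\tau\le N$.

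In the No case, view a hitting set as a list $A_w$ for each $w$. Suppose $uv$ is a game edge with $|A_u|,|A_v|\le\ell$. Then $\pi(A_u)$ meets $A_v$, since otherwise a set $Z$ avoiding $\pi(A_u)$ and containing $A_v$ gives a missed edge. By Lemma 5, more than $N/4$ lists must be longer than $\ell$. Hence $\tau>\ell N/4$.

The edges of $H$ have size $\ell^{O(1)}$, and its degrees are $2^{O(\ell)}$. Greedy coloring partitions the edges into $c=2^{O(\ell)}$ matchings, and we round $c$ up to a power of two. Put $\varepsilon=1/(2|\Sigma|)$. Then $\varepsilon h=N/2$ and $L=2^{O(\ell)}$.

**Part (a).** For constant $\ell$, Theorem 6(b) gives a deterministic polynomial-time reduction with gap at least $\ell/4-1/2$. The constant $\ell$ is arbitrary.

**Part (b).** Take $\ell=\lceil\log\log s\rceil$ and apply Theorem 6(a). In the Yes case, $\mathrm{OPT}\le KN$ always. In the No case, apply Markov's inequality to the nonnegative variable $K\tau-\mathrm{OPT}$. With probability at least $1/2$,
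$$\mathrm{OPT}\ge K(\tau-N)>(\ell/4-1)KN.$$
The running time and the output size $n$ are at most
$$2^{2^{O(\ell)}\log s}=2^{\mathrm{polylog}\,s}.$$
In particular, $\log\log n=O(\ell)$. For a sufficiently small constant $\gamma$, a $\gamma\log\log n$-approximation separates the two cases. Repetition then decides 3SAT with bounded error in quasi-polynomial time. ∎

## 5. Proof of Theorem 2

A *monotone system of width $m$* consists of a bipartite multigraph $(U,V,F)$ and, for each edge $f$, a nonempty family $\Phi_f$ of pairs of subsets of $[m]$. Each $\Phi_f$ is closed under enlarging either set.

A *solution* assigns a set $T_w\subseteq[m]$ to each vertex so that $(T_u,T_v)\in\Phi_f$ for every edge $f=uv$. Its cost is $\sum_w|T_w|$.

**Theorem 7.** Given a monotone system of width $m$ and minimum cost $\mu$, one can construct a prefix instance of Rectangle Cover with
$$\tfrac12\,4^m\mu\le\mathrm{OPT}\le4^m\mu.$$
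It has at most $16^m|F|$ points and $m4^m(|U|+|V|)$ rectangles. The time is polynomial in $2^m$ and the size of the graph.

*Proof.* For $\alpha,\alpha'\in\{0,1\}^m$, write $\Delta(\alpha,\alpha')=\{i:\alpha_i\ne\alpha'_i\}$.

**Points.** For $u\in U$, $v\in V$ and $\alpha,\alpha',\beta,\beta'\in\{0,1\}^m$, consider the pair of words
$$\bigl(\ \alpha_1\cdots\alpha_m\ v\ \beta'_m\cdots\beta'_1\ ,\quad\beta_1\cdots\beta_m\ u\ \alpha'_m\cdots\alpha'_1\ \bigr).\tag{4}$$
Include it as a point exactly when some edge $f=uv$ has
$$\bigl(\Delta(\alpha,\alpha'),\Delta(\beta,\beta')\bigr)\notin\Phi_f.$$

**Rectangles.** For all $u\in U$, $v\in V$, $i\in[m]$ and $\alpha,\beta,z\in\{0,1\}^m$, create the following rectangles.

| Rectangle | First prefix | Second prefix |
|---|---|---|
| $R(u,i,\beta,z)$ | $z_1\cdots z_i$ | $\beta\ u\ z_m\cdots z_i$ |
| $R(v,i,\alpha,z)$ | $\alpha\ v\ z_m\cdots z_i$ | $z_1\cdots z_i$ |

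The first two arguments are the rectangle's *type*. There are $4^m$ rectangles of each type.

The pair (4) lies only in rectangles belonging to its own vertices $u$ and $v$. It lies in a rectangle of type $(u,i)$ if and only if $\alpha_i=\alpha'_i$. In that case the rectangle is unique: it is $R(u,i,\beta,z)$ with
$$z=(\alpha_1,\dots,\alpha_i,\alpha'_{i+1},\dots,\alpha'_m).\tag{5}$$
The symmetric statement holds for type $(v,i)$.

**Upper bound.** Given a solution, choose all rectangles of the types $(w,i)$ with $i\in T_w$. For a point (4) of the instance, monotonicity implies that $T_u\not\subseteq\Delta(\alpha,\alpha')$ or $T_v\not\subseteq\Delta(\beta,\beta')$. So the point is covered.

**Lower bound.** Let $\mathcal S$ be a cover. Fix $u$ and $\beta$, and let $z^{\oplus i}$ denote $z$ with bit $i$ flipped. Call $(i,z)$ *blocked* if $\mathcal S$ contains $R(u,i,\beta,z)$ or $R(u,i,\beta,z^{\oplus i})$. Define
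$$\psi_i(z)=\begin{cases}z^{\oplus i}&\text{if }(i,z)\text{ is blocked},\\ z&\text{otherwise.}\end{cases}$$
The pairs $(i,z)$ and $(i,z^{\oplus i})$ are blocked together. Therefore $\psi_i$ is a permutation of $\{0,1\}^m$.

Given $\alpha$, put $z^{(m)}=\alpha$ and $z^{(i-1)}=\psi_i(z^{(i)})$ for $i=m,\dots,1$. Define
$$\alpha'=z^{(0)},\qquad T_u(\alpha,\beta)=\Delta(\alpha,\alpha').$$
Then $z^{(i)}$ is the word (5). Moreover, $i\in T_u(\alpha,\beta)$ exactly when $(i,z^{(i)})$ is blocked. Two facts follow.

1. For all $v$ and $\beta'$, the pair (4) lies in no rectangle of $\mathcal S$ belonging to $u$. Indeed, it lies in a rectangle of type $(u,i)$ only when $(i,z^{(i)})$ is not blocked, and that rectangle is $R(u,i,\beta,z^{(i)})$.
2. Each map $\alpha\mapsto z^{(i)}$ is a bijection. Hence $\sum_\alpha|T_u(\alpha,\beta)|$ equals the number of blocked pairs. This is at most twice the number of rectangles $R(u,\cdot,\beta,\cdot)$ in $\mathcal S$.

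Define $\beta'$ and $T_v(\alpha,\beta)$ symmetrically from $(v,\alpha,\beta)$.

Now fix $(\alpha,\beta)$. For any edge $uv$, combine the word $\alpha'$ obtained from $u$ with the word $\beta'$ obtained from $v$. By fact 1 and its symmetric version, the resulting pair (4) is not covered by $\mathcal S$. So it is not a point of the instance. This means that $(T_u(\alpha,\beta),T_v(\alpha,\beta))$ satisfies every constraint on $uv$.

Thus the sets $T_w(\alpha,\beta)$ form a solution for each of the $4^m$ pairs $(\alpha,\beta)$. By fact 2,
$$4^m\mu\le\sum_{\alpha,\beta}\sum_w|T_w(\alpha,\beta)|\le2|\mathcal S|.\qquad∎$$

The size in Theorem 7 is exponential in the width, so we cannot afford one position for each label. We encode labels by small sets instead, using a standard disperser argument.

**Lemma 8.** Let $|\Sigma|\ge2$ and $d=\lceil\log|\Sigma|\rceil$. In time $\mathrm{poly}(|\Sigma|,2^m)$ one can find sets $S_a\subseteq[m]$, for $a\in\Sigma$, each of size at most $d$, with the following property. Every $T\subseteq[m]$ with $|T|\le m/2$ contains $S_a$ for at most $m+1$ labels $a$.

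*Proof.* Form each $S_a$ from $d$ independent uniform samples from $[m]$. For $|T|\le m/2$, let $X_T$ count the labels with $S_a\subseteq T$. Then
$$\mathbb E\,2^{X_T}\le(1+2^{-d})^{|\Sigma|}<4,\qquad\text{so}\qquad\mathbb E\sum_{|T|\le m/2}2^{X_T}<2^{m+2}.$$
Fix the samples one at a time without increasing the conditional expectation. That expectation is a sum of at most $2^m$ explicit products, so it can be computed in the stated time. At the end, every $X_T$ is at most $m+1$. ∎

**Proof of Theorem 2.** Apply Lemma 5 with $\ell=m+1$. We may assume every edge has a satisfying pair, since otherwise the formula is known to be unsatisfiable. Define
$$\Phi_f=\{(T,T'):\ S_a\subseteq T\text{ and }S_b\subseteq T'\text{ for some }(a,b)\text{ satisfying }f\}.$$

In the Yes case, encoding a satisfying labeling gives $\mu\le dN$.

In the No case, take any solution. Give each vertex with $|T_w|\le m/2$ the list $\{a:S_a\subseteq T_w\}$. These lists have size at most $\ell$, and every edge between two such vertices has a satisfying pair in its lists. By Lemma 5, more than $N/4$ vertices have $|T_w|>m/2$. Hence $\mu>mN/8$.

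Theorem 7 now gives Rectangle Cover instances with gap at least $m/(16d)$.

For part (a), take $m=\lceil\log s\rceil$ and use Lemma 5(ii) with $\eta/2$ in place of $\eta$. The reduction is polynomial, $\log n=\Theta(m)$, and the gap is $\Omega(m^{1-\eta/2})$. For large $s$ this exceeds $(\log n)^{1-\eta}$.

For part (b), take $m=\lceil\log s\cdot\log\log s\rceil$ and use Lemma 5(i). The time is $2^{O(m)}=s^{O(\log\log s)}$. Again $\log n=\Theta(m)$, and now $d=O(\log m)$. The gap is $\Omega(\log n/\log\log n)$. ∎

## 6. Proof of Theorem 3

A *trace* on a set $X$ is a nonempty intersection of $X$ with a range. A *fractional hitting set* is a vector $z\in[0,1]^P$ that gives every range mass at least 1.

The next lemma is the quasi-uniform sampling theorem of [V, CGKS]. We include a proof because we need its constant to be independent of $\varphi$.

**Lemma 9.** Let $\varphi\ge2$. Suppose that, for every $X\subseteq P$ and $k\ge1$, there are at most $\varphi|X|k^2$ traces on $X$ of size at most $k$. Given a fractional hitting set $z$, one can sample in polynomial time a hitting set that contains each point $p$ with probability $O(z_p\log\varphi)$.

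*Proof.* Put $k_0=|P|$. Let $X_0$ consist of $\lfloor2k_0z_p\rfloor$ copies of each point $p$. Every range contains at least $k_0$ copies, and the trace bound also holds for sets of copies.

We maintain that every range not yet hit contains at least $k_i$ members of $X_i$. Let $C$ be a large absolute constant. While $k=k_i>C\log\varphi$, perform two steps.

First, order $X_i$ by repeatedly removing a member that lies in at most $\varphi k^3$ traces of size exactly $k$ on the remaining set. Such a member exists by averaging. Assign those traces to it. Every range not yet hit contains an assigned trace: consider the moment when its number of remaining members drops from $k$ to $k-1$.

Second, form $X_{i+1}$ by keeping each member of $X_i$ independently with probability $1/2$, and put
$$k_{i+1}=\Bigl\lceil k/2-\sqrt{k\ln(\varphi k^5)}\Bigr\rceil.$$
Add a member of $X_i$ to the solution if one of its assigned traces keeps fewer than $k_{i+1}$ members. This preserves the invariant. By Hoeffding's inequality and a union bound, a given member is added with conditional probability at most $k^{-2}$.

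When the loop stops, at index $t$, add all of $X_t$.

For $i<t$ we have
$$(1-\delta_i)k_i/2\le k_{i+1}\le k_i/2,\qquad\text{where }\delta_i=2\sqrt{\ln(\varphi k_i^5)/k_i}.$$
Since $k_i>2^{t-1-i}C\log\varphi$, taking $C$ large ensures $\sum_{i<t}\delta_i\le1/2$. Hence $2^{-i}\le2k_i/k_0$ for all $i\le t$. In particular $k_t\ge1$, so the output is a hitting set.

A copy belongs to $X_i$ with probability $2^{-i}$. It is therefore selected with probability at most
$$\sum_{i<t}\frac{2}{k_0k_i}+\frac{2k_t}{k_0}=O\Bigl(\frac{\log\varphi}{k_0}\Bigr).$$
Summing over the copies of $p$ proves the lemma. ∎

We also use the bound of Clarkson and Shor [CS]: halfspaces have $O(|X|k^2)$ traces of size at most $k$ on a set $X\subset\mathbb R^3$. The same bound holds for octants. Indeed, for integer coordinates, the conditions $p_i\le a_i$ for $i=1,2,3$ are equivalent to $\sum_i4^{p_i-a_i}\le3$. This is a halfspace in the coordinates $4^{p_i}$.

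**Proof of Theorem 3(a).** Replace coordinates by their ranks. Every integer interval is a union of at most two intervals, each a prefix or suffix of a dyadic interval. Thus every box is a union of at most eight *corner boxes*, each the intersection of a dyadic box with an octant.

Each point lies in $O(\log^3n)$ dyadic boxes. Summing the octant bound over all dyadic boxes shows that corner boxes satisfy the hypothesis of Lemma 9 with $\varphi=O(\log^3n)$.

Compute a fractional hitting set $z$ of minimum weight. Replace each input box by one of its corner boxes of mass at least $1/8$. Apply Lemma 9 to $\min(8z,1)$. The result hits all input boxes, and its expected weight is $O(\log\log n)$ times the weight of $z$. ∎

**Proof of Theorem 3(b).** Pass to distinct ranks, breaking ties arbitrarily. Let $z$ be an optimal fractional hitting set, and put $r=\lceil n^{1/d}\rceil$. Form an $r$-ary tree of vertical slabs of depth $d$, whose leaves are single columns. Assign each rectangle to the smallest non-leaf slab that contains it.

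Within each non-leaf slab $B$, cut the points in vertical order into groups of mass in $[r^2,r^2+1)$, allowing a lighter last group. There are at most $z(B)/r^2$ cuts.

First consider rectangles whose points all lie in one group of their assigned slab. For each group, these rectangles have a fractional hitting set of size less than $r^2+1$, and so an integral one of size $O(r^2\log n)$. Find an optimal one by enumeration, in time $n^{O(r^2\log n)}$. Groups at the same depth are disjoint, so the total cost is at most $d\cdot\mathrm{OPT}$.

Every other rectangle spans a cut. Split it into a middle part, which spans a run of whole child slabs, and at most two side parts, each reaching a side of a child slab. One of these parts has mass at least $1/3$.

- For every cut and every run of children, select the run's nearest point above the cut and its nearest point below. This hits every nonempty middle part that spans a cut. The cost is at most $2z(B)$ for each slab $B$, and at most $2d\cdot\mathrm{OPT}$ in total.
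- Within its child slab, a side part is an octant in the coordinates $(x,y,-y)$. Each point lies in $d+1$ slabs. Lemma 9, with $\varphi=O(d)$ and the vector $\min(3z,1)$, hits all side parts of mass at least $1/3$. The expected cost is $O(\log(d+1))\cdot\mathrm{OPT}$.

The union of these sets is the required solution. ∎

## 7. Proof of Corollary 4

**Stabbing.** Scale a Rectangle Hitting instance so that its horizontal coordinates lie in $[0,1]$. Make the replacements
$$(x,y)\ \mapsto\ [x,x+2]\times\{y\},\qquad[a,b]\times J\ \mapsto\ [b,a+2]\times J.$$
The segment stabs the new rectangle exactly when $a\le x\le b$ and $y\in J$. All segments have length 2, so Theorem 1 applies to both stabbing problems.

Conversely, as observed in [CDFSW], represent the segment $[x_1,x_2]\times\{y\}$ by the point $(x_1,x_2,y)$. The segments that stab a given rectangle then form a box. Theorem 3(a) gives the upper bound, even for arbitrary segment weights.

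**Boxes in $\mathbb R^4$.** The rectangle $[a,b]\times[a',b']$ contains $(x,y)$ exactly when
$$(a,-b,a',-b')\le(x,-x,y,-y)$$
coordinatewise. So Rectangle Cover is a special case of hitting orthants in $\mathbb R^4$, and these can be truncated to boxes.

**Balls in $\mathbb R^3$.** We show that every prefix instance can be realized by balls, using the digit spacing and saddle lift of Cao, Xiao and Zhao [CXZ].

Read the words in base $B=4D$. Consider a prefix that leaves $i$ digits free, and let $x_0$ be its value when padded with zeros. Words with that prefix satisfy $|x-x_0|<B^i/4$. All other words satisfy $|x-x_0|>3B^i/4$.

For a range whose prefixes leave $i$ and $j$ digits free, the polynomial
$$\frac{4(x-x_0)^2}{B^{2i}}+\frac{4(y-y_0)^2}{B^{2j}}-1$$
is therefore less than $-1/2$ on its points and positive on all other points. Multiply it by a factor, necessarily at least $1/4$, to obtain
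$$f=x^2+y^2-\theta(x^2-y^2)+\text{affine terms}.$$

Lift every point to $(x,y,\zeta)$, where $\zeta=\kappa(x^2-y^2)$. Choose the rational $\kappa>0$, of polynomial bit length, so that $\zeta^2\le1/8$ at every point. Then $f+\zeta^2$ has the same signs as $f$. On the lifted points it equals
$$x^2+y^2+\zeta^2-(\theta/\kappa)\zeta+\text{affine terms},$$
and the set where this is nonpositive is a ball. All incidences are preserved, so Theorems 1 and 2 carry over to balls.

**Halfspaces in $\mathbb R^4$.** Membership of a point $p\in\mathbb R^3$ in a ball has the form $\|p\|^2+\langle a,p\rangle+b\le0$. This condition is affine in $(p,\|p\|^2)\in\mathbb R^4$, and also affine in $(a,b)\in\mathbb R^4$. Covering by balls is therefore a special case both of covering by halfspaces and of hitting halfspaces in $\mathbb R^4$. ∎

## References

- **[AES]** B. Aronov, E. Ezra, M. Sharir. Small-size ε-nets for axis-parallel rectangles and boxes. *SIAM J. Comput.* 39, 2010.
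- **[BG]** H. Brönnimann, M. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete Comput. Geom.* 14, 1995.
- **[CDFSW]** T. M. Chan, T. C. van Dijk, K. Fleszar, J. Spoerhase, A. Wolff. Stabbing rectangles by line segments: how decomposition reduces the shallow-cell complexity. ISAAC 2018; arXiv:1806.02851.
- **[CG]** T. M. Chan, E. Grant. Exact algorithms and APX-hardness results for geometric packing and covering problems. *Comput. Geom.* 47, 2014.
- **[CGKS]** T. M. Chan, E. Grant, J. Könemann, M. Sharpe. Weighted capacitated, priority, and geometric set cover via improved quasi-uniform sampling. SODA 2012.
- **[CPST]** X. Chen, J. Pach, M. Szegedy, G. Tardos. Delaunay graphs of point sets in the plane with respect to axis-parallel rectangles. *Random Structures Algorithms* 34, 2009.
- **[CS]** K. Clarkson, P. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.* 4, 1989.
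- **[CXZ]** X. Cao, W. Xiao, W. Zhao. Superlinear strong ε-nets for three-dimensional Euclidean balls and axis-parallel ellipses. arXiv:2612.15139, 2026.
- **[DS]** I. Dinur, D. Steurer. Analytical approach to parallel repetition. STOC 2014; arXiv:1305.1979.
- **[EGR]** K. Elbassioni, R. Gajjala, S. Ray. Tight approximation thresholds for geometric stabbing. arXiv:2607.28062, 2026.
- **[F]** U. Feige. A threshold of ln n for approximating set cover. *J. ACM* 45, 1998.
- **[KSW]** A. Khan, A. Subramanian, A. Wiese. A PTAS for the horizontal rectangle stabbing problem. IPCO 2022; arXiv:2111.05197.
- **[LY]** C. Lund, M. Yannakakis. On the hardness of approximating minimization problems. *J. ACM* 41, 1994.
- **[MoR]** D. Moshkovitz, R. Raz. Two-query PCP with subconstant error. *J. ACM* 57, 2010.
- **[MuR]** N. Mustafa, S. Ray. Improved results on geometric hitting set problems. *Discrete Comput. Geom.* 44, 2010.
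- **[PT]** J. Pach, G. Tardos. Tight lower bounds for the size of epsilon-nets. *J. Amer. Math. Soc.* 26, 2013.
- **[R]** R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27, 1998.
- **[V]** K. Varadarajan. Weighted geometric set cover via quasi-uniform sampling. STOC 2010.
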